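\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\bW}{\mathbb{W}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\Arf}{\operatorname{Arf}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}

\title{Whitney tower filtrations in arbitrary 4--manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine when a collection of disks or $2$--spheres in a compact oriented $4$--manifold is homotopic to one that supports a Whitney tower of order $n$, framed or twisted. There is no restriction on $n$, on the fundamental group, or on the intersection form. The answer is a lifting problem: the surgered boundary must map to a complex built from a spine of the $4$--manifold and a free nilpotent group, with vanishing Arf invariants and, for framed towers of even order, a vanishing Sato-Levine invariant.

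It follows that, up to tying trefoils into the boundary, the Whitney tower filtrations depend only on the homotopy type of the $4$--manifold relative to its boundary, and disks that embed in the sense of homotopy theory support Whitney towers of every order.
\end{abstract}

\keywords{Whitney towers, gropes, twisted Whitney disks, Milnor invariants, Arf invariants, Poincar\'e embeddings}

\maketitle

\section{Introduction}\label{sec:intro}

A \emph{Whitney tower} on immersed disks in a $4$--manifold consists of successive layers of Whitney disks. It has \emph{order} $n$ if all intersections of order less than $n$ are paired, and it can then be traded for disjoint capped gropes of class $n+1$ \cite{S}. Conant, Schneiderman and Teichner \cite{CST1,CST2} used such towers, and a \emph{twisted} variant, to filter the links in $S^3=\partial B^4$. They described the graded quotients by Milnor invariants and conjectural higher-order Arf invariants. This paper characterizes the corresponding filtrations in every compact oriented $4$--manifold.

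Let $X$ be a compact connected oriented smooth $4$--manifold with fundamental group $\pi$. Let $L\subset\partial X$ be a framed link, and let $A=A_1,\dots,A_m$ be maps of disks bounded by its components. We say that $A$ \emph{admits} a Whitney tower if it is homotopic rel boundary to the order zero disks of one. The pairs $(L,A)$ which admit a framed, respectively twisted, tower of order $n$ form filtrations
\[
\dots\subseteq\bW_2(X)\subseteq\bW_1(X)
\qquad\text{and}\qquad
\dots\subseteq\bW^\infty_2(X)\subseteq\bW^\infty_1(X)
\]
which agree in odd orders. (The symbol $\infty$ denotes a twist.)

Schneiderman and Teichner \cite{ST2} assign to a framed tower $\cW$ of order $n$ a sum of decorated trees $\tau_n(\cW)\in\cT_n(\pi,m)$, and show that the order can be raised if this sum vanishes. But $\tau_n(\cW)$ depends on $\cW$, because Whitney disks can be tubed into $2$--spheres. This indeterminacy is understood in orders zero and one \cite{W,ST1}. From order two on it is nonlinear, and determining it is named in \cite[Sec.~1.5]{ST3} as the main open problem of the theory, already for trees with distinct labels. In higher orders the known results concern special situations, such as the $4$--ball, homology $4$--balls \cite{Cha}, and disks with algebraic duals.

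\subsection{Formal slicings}\label{subsec:formal}
We begin with two reductions. A collection of $2$--spheres becomes a collection of disks after removing a $4$--ball which meets each sphere in a trivial disk; then $L$ is an unlink with framings $-A_i\cdot A_i$. Next, a Whitney tower misses the cocores of the $3$--handles of $X$ by general position. So $A$ admits a tower if and only if one of its lifts to the exterior of these arcs does. It therefore suffices to treat a \emph{$2$--handlebody}: $X$ is obtained from $X_1=\natural\,S^1\times B^3$ by attaching $2$--handles.

Let $c\colon X\to C$ be the collapse onto the spine of $X$, a $2$--complex with one vertex. Its $1$--skeleton $C^1$ has free fundamental group $\Gamma=\pi_1X_1$, and its $2$--cells are attached along words $r_k\in\Gamma$. Put
\[
\Gamma^+=\Gamma*\langle x_1,\dots,x_m\rangle,\qquad N=\ker(\Gamma^+\to\Gamma),\qquad P_n=\Gamma^+/N_{n+1},
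\]
where $N=N_1\supset N_2\supset\cdots$ is the lower central series. Given elements $u_k\in N$, attach $2$--cells to the classifying space of $P_n$ along the deformed relators:
\[
K=K_n(u)=BP_n\cup_{r_ku_k}e^2 .
\]
Killing the $x_i$ defines a map $p\colon K\to C$. One should think of $K$ as a candidate for the complement of the disks, with meridians $x_i$.

Let $M$ be the result of surgery on $L$. A map $f\colon M\to K$ is \emph{standard} if it projects the $i$th surgery solid torus onto the circle $x_i$. Then $pf$ is constant on the solid tori, so it determines a map $\bar f\colon\partial X\to C$ which is constant on a tubular neighborhood $\nu L$.

\begin{defn}\label{def:formal}
A \emph{formal slicing} of $A$ of order $n$ consists of elements $u_k\in N$, a standard map $f\colon M\to K_n(u)$, and a homotopy $H$ from $c|_{\partial X}$ to $\bar f$, such that the null-homotopy $H|_{L\times[0,1]}$ of $c|_L$ is homotopic rel $L$ to $cA$.
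\end{defn}

A formal slicing has an Arf invariant $\Arf\in\Z_2^m$, defined by transversality. For even $n$ it has a Sato-Levine invariant $\SL$, which is a projection of $f_*[M]\in H_3(K)$. The definitions are in \ref{subsec:trivializations} and \ref{subsec:invariants}. Here is the main result.

\begin{thm}\label{thm:main}
Let $X$ be a $2$--handlebody, with any handle decomposition, and let $n\geq1$.
\begin{enumerate}
\item $A$ admits a twisted Whitney tower of order $n$ if and only if it has a formal slicing of order $n$ which, in case $n\geq3$, satisfies $\Arf=0$.
\item For even $n$, $A$ admits a framed Whitney tower of order $n$ if and only if it has a formal slicing of order $n$ with $\Arf=0$ and $\SL=0$.
\end{enumerate}
\end{thm}

We do not write down a list of intersection relations. The indeterminacy is carried by the unknowns $u$ and $f$, and it is determined as follows.

\begin{cor}\label{cor:values}
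Let $t\in\cT_n(\pi,m)$, and let $A_t$ be a band sum of $A$ with the disks bounded by a link realizing $-t$. Then $t=\tau_n(\cW)$ for some framed order $n$ tower $\cW$ admitted by $A$ if and only if $A_t$ satisfies the criterion of Theorem~\ref{thm:main} for a framed tower of order $n+1$.
\end{cor}

\subsection{Homotopy invariance}\label{subsec:intro-invariance}
In the next two theorems $X$ need not be a $2$--handlebody. We say that $A$ admits a tower \emph{up to trefoils} if it does so after a local trefoil is tied into some of the components of $L$. For spheres this amounts to allowing one cone point on each.

\begin{thm}\label{thm:invariance}
Let $h\colon X^\dagger\to X$ be a degree one map which is a diffeomorphism on the boundary and an isomorphism on homology with coefficients in $\Z[\pi_1X]$, for instance a homotopy equivalence. If $A$ admits a framed (twisted) Whitney tower of order $n$ in $X^\dagger$, then up to trefoils so does $hA$ in $X$.
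\end{thm}

Let $M^+$ be the trace of the surgery on $L$, a cobordism between $\partial X$ and $M$. The inclusion of $\partial X$ and the disks $A$ define a map $M^+\to X$. A \emph{homotopy complement} for $A$ is a CW complex $B$ with a map $M\to B$, such that $M^+\to X$ extends to a homotopy equivalence
\[
B^+:=B\cup_MM^+\longrightarrow X .
\]
The exterior of framed slice disks is an example, and so is the complement in a Poincar\'e embedding.

\begin{thm}\label{thm:poincare}
If $A$ has a homotopy complement, then up to trefoils $A$ admits framed Whitney towers of every order.
\end{thm}

The trefoils cannot be omitted, since any knot in $\partial B^4$ has the homotopy complement $S^1$. In codimension at least three, and in high dimensions, Poincar\'e embeddings can be realized by embeddings \cite[Ch.~11]{W}. Theorem~\ref{thm:poincare} is the finite order form of this principle for disks in $4$--manifolds, and it holds for all fundamental groups.

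The criterion also detects obstructions in closed simply connected manifolds. In \ref{subsec:fano} we show that the seven orthogonal classes in $\CP^2\#7\overline{\CP}{}^2$ given by the lines of the Fano plane admit no twisted tower of order $2$.

\subsection{Summary of the proof}\label{subsec:summary}
There are four steps.
\begin{enumerate}
\item For $X=B^4$, Theorem~\ref{thm:main} amounts to the triviality of the higher-order Arf invariants, contrary to the conjecture in \cite{CST1,CST2}. This local statement is an input to our argument, and Section~\ref{sec:ball} proves it so that the paper is self-contained. Our subject is the passage from the ball to a general $4$--manifold.
\item Section~\ref{sec:1-handlebody} treats $1$--handlebodies, where $\tau_n$ has no indeterminacy from $2$--spheres and the fundamental group is torsion-free.
\item Section~\ref{sec:lifting} converts a formal slicing into handle slides of $L$, after which the whole problem lies in $X_1$. This gives sufficiency.
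\item Any tower lies in the $1$--skeleton of \emph{some} handle decomposition. Section~\ref{sec:spine} transfers formal slicings from one spine to another by successive approximation. This gives necessity, and also Theorems~\ref{thm:invariance} and~\ref{thm:poincare}.
\end{enumerate}

Several ideas come from earlier work. Mapping the surgered manifold to the classifying space of a nilpotent group is due to Orr \cite{O}; see also \cite{IO}, and \cite{Ste} for links in other $3$--manifolds. Trading $2$--handles for extra link components is the relative slice method of Freedman and Lin \cite{FL}. Nilpotent quotients of complements are controlled by the theorems of Stallings and Dwyer \cite{Sta,D}, as in \cite{FT,CST3}. Section~\ref{sec:ball} combines equivariant surgery presentations, as in \cite{GK}, with the familiar lifting of quadratic forms across a nilpotent ideal.

\section{Whitney towers}\label{sec:towers}

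We use the definitions of \cite[Sec.~2]{CST1}. In particular, a twisted tower of order $2k$ may have twisted Whitney disks of order at least $k$, and a twisted tower of odd order is framed.

For a set of labels $\Lambda$, let $\cT_j(\Lambda)$ be the group of order $j$ trees modulo AS and IHX. Let $\sL_j(\Lambda)$ be the degree $j$ part of the free Lie ring, and let $\sD_j$ be the kernel of the bracket $\sL_1\otimes\sL_{j+1}\to\sL_{j+2}$. The map $\eta\colon\cT_j\to\sD_j$ sums over all choices of a root. On twisted trees it is given by $\eta(J^\infty)=\frac12\eta\langle J,J\rangle$.

\subsection{Results to be used}\label{subsec:facts}
\begin{enumerate}
\item[(W1)] \emph{Splitting} \cite{CST1}. We may assume that the double points and Whitney disks of a tower lie in disjoint $4$--balls, each of which meets $A$ in a union of disks. The boundaries of these disks form the \emph{local links}. Lifting a ball to the universal cover labels its disks by elements of $\Lambda=\pi\times\{1,\dots,m\}$. Thus $\tau_j(\cW)$ lies in the coinvariants $\cT_j(\Lambda)_\pi=\cT_j(\pi,m)$, and similarly for the twisted invariant $\tau_j^\infty(\cW)$.

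\item[(W2)] \emph{Raising the order} \cite[Thm.~2]{ST2}. If disks in any $4$--manifold support a framed tower of order $j$ with $\tau_j=0$, then they admit a framed tower of order $j+1$.

\item[(W3)] \emph{Realization} \cite{CST1}. Any collection of trees and twisted trees is the intersection forest of a tower in $B^4$. A boundary twist exchanges a twisted tree $(i,J)^\infty$ for the tree $\langle(i,J),J\rangle$, which is $2$--torsion.

\item[(W4)] \emph{Milnor and Arf invariants} \cite[Thm.~6, Lem.~10]{CST3}. If a link bounds a twisted tower $\cW\subset B^4$ of order $j$, then its longitudes lie in the $(j+1)$st term of the lower central series, and its order $j$ Milnor invariant is $\mu_j=\eta(\tau_j^\infty(\cW))$. If a knot bounds a twisted tower of order $2$, its Arf invariant is the sum mod $2$ of the twistings of the order $1$ Whitney disks.

\item[(W5)] \emph{The Levine conjecture} \cite{L,CST4}, \cite[Sec.~5]{CST2}. The kernel of $\eta$ on $\cT_{2k-1}$ is spanned by the trees $\langle(i,J),J\rangle$. On $\cT_{2k}$ the map $\eta$ is injective, and $\eta(J^\infty)\mapsto J$ gives an isomorphism $\sD_{2k}/\eta(\cT_{2k})\cong\Z_2\otimes\sL_{k+1}$.

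\item[(W6)] \emph{The $4$--ball} \cite[Cor.~1.16]{CST2}, \cite[Prop.~14]{CST3}. A link bounds a twisted tower of order $n$ in $B^4$ if and only if its Milnor invariants of order less than $n$ and its invariants $\Arf_k$ with $4k-2<n$ vanish. Here $\Arf_1$ consists of the Arf invariants of the components. All $\Arf_k$ with $k\geq2$ are trivial if the untwisted Bing double of the figure-eight knot bounds a twisted tower of order $7$.

\item[(W7)] \emph{Gropes} \cite{S}. In a simply connected $4$--manifold, a link bounds a framed tower of order $n$ if and only if it bounds disjoint gropes of class $n+1$. For links in $\partial B^4$ the smooth and locally flat filtrations agree \cite[Rem.~2.1]{CST2}.
\end{enumerate}

\subsection{Band sums with local links}\label{subsec:band}
Let $X$ be a $2$--handlebody, so that $\pi_1\partial X\to\pi$ is onto. Let $L'\subset S^3$ have components labeled by elements of $\Lambda$. Place its mirror image $-L'$ in a small ball in $\partial X$, and join each component labeled $(g,i)$ to $L_i$ by a band representing $g$. Call the result $L-L'$. It bounds the band sum of $A$ with disks near the small ball, and towers for $L-L'$ are understood to be on disks in this class.

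\begin{lem}\label{lem:band}
Let $L'$ bound a tower $\cW'\subset B^4$. If $A$ admits a tower $\cW$, then $L-L'$ bounds a tower whose intersection forest is $t(\cW)-t(\cW')$. If $L-L'$ bounds a tower $\cW^\#$, then $A$ admits a tower whose intersection forest is $t(\cW^\#)+t(\cW')$.
\end{lem}

\begin{proof}
For the first statement, band together $\cW$ and the mirror image of $\cW'$. For the second, add a collar to $X$ containing the planar cobordism from $L-L'$ to $L\amalg-L'$. Then cap off $-L'$ from the outside by a boundary sum with $(B^4,\cW')$.
\end{proof}

\section{Links in the $3$--sphere}\label{sec:ball}

\begin{prop}\label{prop:ball}
A framed link in $S^3$ bounds a twisted Whitney tower of order $n\geq1$ in $B^4$ if and only if its Milnor invariants of order less than $n$ vanish and, in case $n\geq3$, its components have trivial Arf invariant.
\end{prop}

\begin{proof}
By (W6) and (W7) it suffices to show that the Bing double $L$ of the figure-eight knot bounds disjoint locally flat gropes of class $8$ in $B^4$. Let $F$ be the free group of rank two, let $I\subset\Z F$ be the augmentation ideal, and write $\Tr\zeta=\zeta+\bar\zeta$.

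\textbf{A surgery description.}
The figure-eight knot arises from an unknot $O$ by $\epsilon$--surgery, $\epsilon=\pm1$, on an unknot $\gamma$ which is null-homotopic in $S^3\smallsetminus O$. The Bing double of $O$ is an unlink $U$ with group $F$, in which the meridian of $O$ is a commutator $t$. Attach a $2$--handle to $B^4$ along $\gamma$ to get $W$. Then $\partial W=S^3$, and $U$ becomes $L$ in this sphere. The equivariant self-linking number $\lambda$ of $\gamma$ in $S^3\smallsetminus U$ is a symmetric Laurent polynomial in $t$ with augmentation $\epsilon$. Since $t-1\in I^2$, we have $\epsilon\lambda\in1+\Tr(I^2)$.

\textbf{Improving the self-linking number.}
Let $\zeta\in I^k$ with $k\geq2$, and write $\zeta=\sum w_a(g_a-1)$ with $w_a\in I^{k-1}$ and $g_a\in F$. The identity $(g-1)(\bar g-1)=-\Tr(g-1)$ shows that $\zeta\bar\zeta\in\Tr(I^{2k-1})$. Hence
\[
(1-\zeta)(1+\Tr\zeta)(1-\bar\zeta)=1+\zeta\bar\zeta-\Tr(\zeta\Tr\zeta)+\Tr(\zeta\zeta\bar\zeta)
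\]
lies in $1+\Tr(I^{2k-1})$. As $2k-1>k$, iteration gives $q\in1+I$ with $\epsilon q\lambda\bar q\in1+\Tr(I^7)$.

Band together parallel copies of $\gamma$ in $S^3\smallsetminus U$, according to the terms of $q$. This gives a null-homotopic framed knot $\gamma'$ with self-linking number $q\lambda\bar q$. It bounds an embedded disk made from parallel copies of the core of the $2$--handle. So $W$ contains $W'=B^4\cup_{\gamma'}(\text{$2$--handle})$ in its interior, and $L$ is joined to $U\subset\partial W'$ by disjoint annuli outside $W'$.

The group $I^7$ is spanned by the products $\zeta=(g_1-1)\cdots(g_7-1)g$, where the $g_a$ are conjugates of generators. For such a product take a comb-shaped tree clasper \cite{H} whose two end leaves are meridians of $\gamma'$ and whose other seven leaves are meridians of $U$ representing the $g_a$. Surgery on it can be viewed in two ways.

First, it fixes $U$ and bands $\gamma'$ to an iterated commutator of a meridian of $\gamma'$ with the $g_a$. This keeps $\gamma'$ null-homotopic. In the $F$--cover the commutator is homologous to $\pm\zeta$ times the meridian, so the self-linking number changes by $\pm\Tr\zeta$, and either sign can be arranged. Second, it fixes $\gamma'$ and changes $U$ by a grope cobordism of class $8$ \cite{CT}.

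After finitely many such surgeries we obtain an unlink $U'$, in whose complement $\gamma'$ is null-homotopic with self-linking number exactly $\epsilon$. It is joined to $U$ by disjoint annulus-like gropes of class $8$ in a collar of $\partial W'$.

\textbf{Splitting off the $2$--handle.}
The standard disks for $U'$ in $B^4\subset W'$ have complement with group $F$. This complement contains an immersed sphere $e$ with $\lambda(e,e)=\epsilon$.

A finger move, together with its clean Whitney disk, does not change the fundamental group of the complement. The meridian of the Whitney disk is the commutator of the meridians of the two sheets. A finger move without its Whitney disk kills this commutator. So seven successive finger moves with Whitney disks, each pushing the previous Whitney disk through an order zero disk, followed by one more without a Whitney disk, kill a prescribed left-normed commutator of length $9$ in the generators. The unpaired intersections have order $7$. Do this for all such commutators, near arcs which miss $e$. Then $U'$ bounds a framed tower of order $7$ whose exterior $V\subset W'$ has $\pi_1V=F/F_9$ and contains $e$.

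This group is nilpotent, hence good, and it is torsion-free. By \cite[Thm.~10.3]{FQ}, either $V$ or its star partner $*V$ is homeomorphic to $V_0\#\epsilon\CP^2$. (The correction in \cite{Sto} only concerns groups with $2$--torsion.) Here $*V$ has the same boundary as $V$, and $*V\#\CP^2\cong V\#{*\CP^2}$. In either case, replacing $V$ by $V_0$ turns $W$ into a simply connected manifold with $H_2=0$ and boundary $S^3$. By Freedman's theorem \cite{FQ} it is homeomorphic to $B^4$. It still contains the annuli, the annulus-like gropes and the tower. Converting the tower into gropes inside its regular neighborhood \cite{S} gives the required gropes bounded by $L$.
\end{proof}

\section{Links in the boundary of a $1$--handlebody}\label{sec:1-handlebody}

In this section $L$ is a framed link in $Y=\partial X_1$ with null-homotopic components, and $\Lambda=\Gamma\times\{1,\dots,m\}$. Since $X_1$ is aspherical, the disks $A$ are unique up to homotopy. The group $N$ is free on the elements $gx_ig^{-1}$ with $g\in\Gamma$, so $N_j/N_{j+1}=\sL_j(\Lambda)$. We make two observations for repeated use.

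\begin{enumerate}
\item[(G)] Suppose a subgroup of $P_n$ maps onto $\Gamma$ and contains a conjugate of each $x_i$. Then the conjugates of these elements within the subgroup generate $N/N_2$, and hence generate the nilpotent group $N/N_{n+1}$. In particular the subgroup is $P_n$.

\item[(M)] The groups $\cT_j(\Lambda)$, $\sL_j(\Lambda)$ and $\sD_j(\Lambda)$ are graded by \emph{multidegree}, the multiset of labels used. As $\Gamma$ is torsion-free, it permutes the multidegrees freely. Fix one \emph{preferred} multidegree in each orbit. The coinvariants are then the sum of the preferred summands. So a graded equivariant map has the expected kernel on coinvariants: the coinvariants of its kernel.
\end{enumerate}

\subsection{Trivializations and their Milnor invariants}\label{subsec:trivializations}
A \emph{trivialization} of $L$ of order $n$ is a homomorphism $\rho\colon\pi_1(Y\smallsetminus L)\to P_n$ over $\Gamma$ which sends the $i$th meridian to a conjugate of $x_i$ and kills the longitudes. We choose base paths so that the meridians go to the $x_i$. A trivialization defines a map from the surgered manifold to $BP_n$, and so a class in $H_3(P_n)$.

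Cap product with the class of the extension $\sL_{n+1}\to P_{n+1}\to P_n$ gives
\[
\mu_n\colon H_3(P_n)\longrightarrow H_1(P_n;\sL_{n+1})\cong(\sL_1\otimes\sL_{n+1})_\Gamma .
\]
The isomorphism holds because $\sL_{n+1}$ is a free $\Z\Gamma$--module, by (M). Write $\mu_n(\rho)$ for the image of the class of $\rho$. It vanishes if $\rho$ lifts to a trivialization of order $n+1$. For even $n$, let $\SL(\rho)$ be the class of $\mu_n(\rho)$ modulo the image of $\eta\colon\cT_n(\Lambda)_\Gamma\to(\sL_1\otimes\sL_{n+1})_\Gamma$.

\begin{lem}\label{lem:longitudes}
Let $L$ bound a twisted Whitney tower $\cW\subset X_1$ of order $j\geq1$.
\begin{enumerate}
\item $L$ has a trivialization of order $j$, and every such trivialization satisfies $\mu_j(\rho)=\eta(\tau^\infty_j(\cW))$, with a suitable sign convention.
\item Let $j\geq2$. For any spin structure on $X_1$ and any Seifert surface $S\subset Y$ for $L_i$, the Arf invariant of $S$ is the sum mod $2$ of the twistings of the Whitney disks which pair self-intersections of $A_i$.
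\end{enumerate}
\end{lem}

\begin{proof}
(1) Remove the balls of (W1) from $X_1$, so that the $A_i$ become disjoint embedded planar surfaces $A_i^\circ$. Let $V$ be their exterior, let $\widetilde V$ be its $\Gamma$--cover, and put $Q=\pi_1\widetilde V$. A choice of meridians and a splitting over $\Gamma$ give a homomorphism $s\colon\Gamma^+\to\pi_1(Y\smallsetminus L)$, and so a homomorphism $N\to Q$.

The universal cover of $X_1$ minus the lifted balls is $2$--connected. By the Thom isomorphism, $H_1\widetilde V$ is free on the meridians, and $H_2\widetilde V$ is generated by the tori around the components of the local links. By (W4) the longitude of each such torus lies in $Q_{j+1}$. So $H_2Q\to H_2(Q/Q_k)$ is zero for $k\leq j+1$. Stallings' exact sequence \cite{Sta} gives $Q_k/Q_{k+1}\cong H_2(Q/Q_k)$ in this range, and the same holds for $N$. By induction $N/N_{j+2}\cong Q/Q_{j+2}$. We obtain
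\[
\psi\colon\pi_1(Y\smallsetminus L)\longrightarrow\pi_1V/Q_{j+2}\cong P_{j+1},
\]
with $\psi s$ the projection.

A parallel copy of $A_i^\circ$ expresses the longitude $\ell_i$ as a product of conjugates of local longitudes. Hence $\psi(\ell_i)\in\sL_{j+1}$, and $\psi$ reduces to a trivialization of order $j$. By (W4), $\sum x_i\otimes\psi(\ell_i)=\eta(\tau_j^\infty(\cW))$ in the coinvariants. The obstruction to lifting the map on the surgered manifold to $BP_{j+1}$ is Poincar\'e dual to the cores of the surgery tori with coefficients $\psi(\ell_i)$. This proves the formula for the reduction of $\psi$.

Let $\rho$ be any trivialization of order $j$, and let $N_L$ be the kernel of $\pi_1(Y\smallsetminus L)\to\Gamma$. As in (G), $s$ maps $P_j$ onto $\pi_1(Y\smallsetminus L)/(N_L)_{j+1}$. So $\rho$ is the reduction of $\psi$ followed by the endomorphism $\rho s$ of $P_j$. This endomorphism lifts to $P_{j+1}$. It is the identity on $N/N_2$, hence on $\sL_{j+1}$, so the same formula holds for $\rho$.

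(2) Let $V_i$ be the exterior of the balls and of $A_i^\circ$ alone. Then $H_1(Y\smallsetminus L_i)\cong H_1V_i$, so the map to $S^1$ which defines $S$ extends over $V_i$. The local linking numbers vanish, so we may take it to be the projection on $A_i^\circ\times S^1$. A regular fiber is a spin $3$--manifold. Its boundary is the union of $S$, a copy of $A_i^\circ$, and Seifert surfaces for the sublinks of the local links which lie on $A_i$. Therefore $\Arf S$ is the sum of the Arf invariants of these sublinks. Each of them has the Arf invariant of a knot obtained by banding its components together \cite{R}, and this is computed by (W4).
\end{proof}

\subsection{Constructing the tower}
\begin{prop}\label{prop:1-handlebody}
Let $\rho$ be a trivialization of $L$ of order $n\geq1$. Consider the condition
\begin{enumerate}
\item[$(*)$] each $L_i$ has a Seifert surface of Arf invariant zero.
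\end{enumerate}
If $n\leq2$ or $(*)$ holds, then $L$ bounds a twisted Whitney tower of order $n$ in $X_1$. If $n$ is even, $(*)$ holds and $\SL(\rho)=0$, then $L$ bounds a framed Whitney tower of order $n$.
\end{prop}

\begin{proof}
The classes of the longitudes in $N/N_2$ record the equivariant linking and self-linking numbers of $L$, so these vanish. After cusp homotopies the disks are framed and have vanishing Wall invariants. So they support a tower of order $1$.

Suppose that $L$ bounds a framed tower $\cW$ of order $j<n$. Then $\eta(\tau_j(\cW))=0$ by Lemma~\ref{lem:longitudes}.

\textbf{The even order case:} If $j$ is even, then $\tau_j(\cW)=0$ by (W5) and (M). So (W2) gives a framed tower of order $j+1$.

\textbf{The odd order case:} Let $j=2k-1$. By (W5) and (M), $\tau_j(\cW)$ is represented by a sum $\sum_a\langle(i_a,J_a),J_a\rangle$. Translate each term by $\Gamma$ so that the rooted tree $(i_a,J_a)$ has preferred multidegree.

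By (W3) there is a link $L'\subset S^3$, with one component for each label that occurs, which bounds a twisted tower $\cW'$ with forest $\sum(i_a,J_a)^\infty$. It also bounds a framed tower of order $j$ with forest $\sum\langle(i_a,J_a),J_a\rangle$. By Lemma~\ref{lem:band} and (W2), $L-L'$ bounds a framed tower $\cW^\#$ of order $2k$. By Lemma~\ref{lem:band} again, $L$ bounds the twisted tower of order $2k$ assembled from $\cW^\#$ and $\cW'$. If $2k=n$ and we want a twisted tower, we are done.

Otherwise the hypotheses give $\SL=0$ in order $2k$, and $(*)$ holds. It suffices to show that $L'$ bounds a framed tower of order $2k$, since this can be used in place of $\cW'$. By Lemma~\ref{lem:longitudes},
\[
\eta(\tau_{2k}(\cW^\#))+\sum\eta\big((i_a,J_a)^\infty\big)\in\eta\big(\cT_{2k}(\Lambda)_\Gamma\big).
\]
By (W5) and (M), the sum $\sum[i_a,J_a]$ vanishes in $(\Z_2\otimes\sL_{k+1})_\Gamma$. Its terms have preferred multidegrees, so it vanishes in $\Z_2\otimes\sL_{k+1}$. Hence $\mu_{2k}(L')\in\eta(\cT_{2k})$, and (W3) gives a link $L''$ which bounds a framed tower of order $2k$ and has $\mu_{2k}(L'')=\mu_{2k}(L')$.

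We claim that the components of $L'$ have trivial Arf invariant. For $k\geq2$ this follows from (W4). For $k=1$, the relation $\sum[i_a,J_a]=0$ says that each pair of distinct labels occurs an even number of times. For each $i$, only one label $\lambda\in\Gamma\times\{i\}$ gives $(\lambda,\lambda)$ a preferred multidegree. By $(*)$ and Lemma~\ref{lem:longitudes}(2), this pair also occurs an even number of times. The claim now follows from (W4).

So Proposition~\ref{prop:ball} shows that the componentwise band sum $L'-L''$ bounds a tower of order $2k+1$, which is framed. By Lemma~\ref{lem:band}, $L'$ bounds a framed tower of order $2k$. This completes the induction.
\end{proof}

\section{Formal slicings and the lifting lemma}\label{sec:lifting}

Let $\alpha_k\subset Y$ be the attaching circles of the $2$--handles of $X$, and let $\beta_k\subset\partial X$ be their belt circles. Let $z_k$ be the center of the $k$th $2$--cell of $C$, and put $z=\{z_k\}$ and $\beta=\bigcup\beta_k$. We take $c^{-1}(z)$ to be the union of the cocores. We also take $p$ to be a homeomorphism over a neighborhood of $z$, and regard $z$ as a subset of $K$ as well. Then $K\smallsetminus z\simeq BP_n$ and $C\smallsetminus z\simeq C^1$ are aspherical.

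\subsection{The invariants of a formal slicing}\label{subsec:invariants}
Since $H_3(K)=H_3(P_n)$, the class $f_*[M]$ has invariants $\mu_n(f)$ and $\SL(f)$ as in \ref{subsec:trivializations}.

Write $TX\cong c^*\xi$ for a bundle $\xi$ over $C$, and fix a spin structure on $\xi|_{C^1}$. A \emph{cycle} consists of the following data:
\begin{itemize}
\item a compact oriented $4$--manifold $Z$ with a framed link $L\subset\partial Z$;
\item a map $\Psi\colon Z\to C$ and a stable isomorphism $TZ\cong\Psi^*\xi$;
\item a standard map $f$ from the surgered boundary to $K$ with $\Psi|_{\partial Z}=\bar f$.
\end{itemize}
A formal slicing gives a cycle: add a collar to $X$, put $\Psi=c\cup H$, and extend the bundle isomorphism over the collar.

Given a cycle, make $\Psi$ and $f$ transverse to $z$. The exterior of the framed surface $\Psi^{-1}(z)$ is a spin $4$--manifold, and its boundary $Y'$ contains $L$. The map $f$ extends to a map $Y'\smallsetminus\nu L\to BP_n$: on $\Psi^{-1}(z_k)\times S^1$ use the projection to $S^1$ followed by the loop $r_ku_k$. Compose with the map $BP_n\to S^1$ given by the exponent sum of $x_i$. A regular fiber is a spin surface bounded by $L_i$, and $\Arf_i\in\Z_2$ is its Arf invariant. Put $\Arf=(\Arf_1,\dots,\Arf_m)$.

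Applied one dimension higher, the same construction shows that $\Arf$ is unchanged by bordisms of cycles which are products near $L$.

\subsection{The lifting lemma}
\begin{lem}\label{lem:lifting}
Let $(u,f,H)$ be a formal slicing of $A$ of order $n$. Then $L$ can be isotoped in $\partial X$ into $Y$ so that the following hold.
\begin{enumerate}
\item The disks $A$, extended by the trace of the isotopy, are homotopic into $X_1$.
\item $L\subset Y$ has a trivialization $\rho$ of order $n$ with $\mu_n(\rho)=\mu_n(f)$, and $\rho(\alpha_k)$ is conjugate to $r_ku_k$.
\item $\Arf_i$ is the Arf invariant of a Seifert surface for $L_i$ in $Y$.
\end{enumerate}
\end{lem}

\begin{proof}
Make $f$ and $H$ transverse to $z$. Then $\Sigma=H^{-1}(z)\subset\partial X\times[0,1]$ is a framed surface. Its bottom level is $\Sigma_0=\beta$, and its top level $\Sigma_1$ misses $\nu L$. The following moves preserve the class of $A$ and the invariants of the formal slicing:
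\begin{enumerate}
\item[(a)] a homotopy of $H$ rel ends, such as one induced by an isotopy of $\Sigma$ rel boundary;
\item[(b)] a homotopy $f_s$ of $f$ through standard maps, with $H$ extended by $\bar f_s$;
\item[(c)] for an ambient isotopy $\varphi_t$ of $\partial X$, replacing $L$, $f$ and $H_t$ by $\varphi_1L$, $f\varphi_1^{-1}$ and $H_t\varphi_t^{-1}$.
\end{enumerate}
We will use them to reach $\Sigma=\beta\times[0,1]$.

By (a), we may assume that the height function on $\Sigma$ is Morse, with the minima below the saddles and the saddles below the maxima. For any regular level $t$ below all the maxima,
\begin{equation}\label{eq:onto}
H_t\colon\pi_1(\partial X\smallsetminus\Sigma_t)\to\Gamma\quad\text{is onto.}
\end{equation}
Indeed, this holds for $t=0$, since $\partial X\smallsetminus\beta\simeq Y\smallsetminus\bigcup\alpha_k$. And the exterior of $\Sigma$ in $\partial X\times[0,t]$ is built from the level $t$ by attaching $2$-- and $3$--handles.

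\textbf{Removing maxima and saddles.}
Suppose that the highest critical point is a maximum or a saddle, and that it is the only one above the level $t$. By (a), we may assume that the part of $\Sigma$ above $t$ is $\Sigma_1\times[t,1]$ together with a small disk or a band $b$. We may also assume that it misses $\nu L\times[t,1]$, and that $H$ is constant on this set. Move (a) also allows us to replace $b$ by any band isotopic to it in $\partial X$ relative to $\Sigma_1$.

We want to lift $H$ over $[t,1]$ to a homotopy of $f$. The lift is prescribed at the top, near $\Sigma$, and on the surgery solid tori. Up to homotopy, the rest of $M\times[t,1]$ is attached as a single cell. For a maximum this is a $1$--cell, which lifts because $P_n\to\Gamma$ is onto.

For a saddle it is a $2$--cell. Its boundary consists of the core of $b$, pushed up to the top level, and a parallel arc along $\Sigma$. This loop determines an element of $P_n$, the \emph{label} of $b$, and the lift exists if the label is trivial. The label maps trivially to $\Gamma$, because $H$ extends over the cell. Now push a finger of $b$ along a path in $\partial X\smallsetminus\Sigma_1$ and across $L_i$. This is an allowed isotopy of $b$, and it multiplies the label by the corresponding conjugate of $x_i^{\pm1}$. By \eqref{eq:onto} and (G), these conjugates generate $N/N_{n+1}$. So we can make the label trivial.

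Since $C\smallsetminus z$ is aspherical, the projection of the lift is homotopic to $H$ relative to the prescribed part. So (a) and (b) remove the portion of $H$ above $t$, and one critical point with it.

\textbf{Removing minima.}
We are left with only minima. After (c), the surface $\Sigma$ is $\beta\times[0,1]$ together with push-ins of disjoint disks $\Delta_a\subset\partial X\smallsetminus\beta$. These disks may meet $L$. The fundamental group of the complement of $\beta\cup L\cup\bigcup\Delta_a$ maps onto $\Gamma$ and contains meridians of $L$. By (G) it maps onto $P_n$.

So if $\partial\Delta_a$ maps to $z_k$, we can join it to $\beta_k$ by an oriented framed band in this complement whose label is trivial. As in the previous step, surgery along the band is realized by a homotopy of $f$. Move (b) then adds a saddle to $\Sigma$ which cancels the minimum. Once all minima have been cancelled by (a), move (c) gives $\Sigma=\beta\times[0,1]$, with the product framing.

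\textbf{Conclusion.}
Now $L$ misses $\beta$, so it lies in $Y$. The null-homotopy $H|_{L\times[0,1]}$ misses $z$, which proves (1). The map $f$ sends the exterior of $\beta$ to $BP_n$, and on $\partial\nu\beta_k$ it factors through the meridian of $\beta_k$. So it extends over the neighborhoods of the $\alpha_k$ in $Y$, and defines $\rho$. The $2$--handles of $X$ give a bordism over $K$ between the two surgered manifolds, which proves (2). Finally $\Psi^{-1}(z)$ is the union of the cocores, so $Y'=Y$, which proves (3).
\end{proof}

\section{Changing the spine}\label{sec:spine}

Throughout this section $X$ is a $2$--handlebody with spine $C$.

\subsection{Successive approximation of relators}
Let $C'$ be another $2$--complex with one vertex, not necessarily finite, with relators $r'_a\in\Gamma'$. Define $N'$, $P'_n$ and $p'\colon K'=K'_n(u')\to C'$ as before.

\begin{prop}\label{prop:transfer}
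Let $C''$ be obtained from $C'$ by attaching $3$--cells along spheres which lift to $K'$. Let $h\colon C''\to C$ be a cellular map such that $h^*\colon H^2(C;\cM)\to H^2(C'';\cM)$ is onto for every $\Z\pi$--module $\cM$.

Then there are elements $u_k\in N$ and a map $\Phi\colon K'\to K_n(u)$ with $p\Phi\simeq hp'$ relative to the circles $x_i$. On $BP_n'$ the map $\Phi$ is induced by a homomorphism $\phi\colon\Gamma'^+\to\Gamma^+$ which fixes the $x_i$ and covers $h_*\colon\Gamma'\to\Gamma$.
\end{prop}

\begin{proof}
We compute in $P_n$, and write $N_j$ for its image there. Given $u$, let $R$ be the normal closure of the elements $r_ku_k$. Then $RN$ is the kernel of $P_n\to\pi$. A formal product of conjugates of the $(r_ku_k)^{\pm1}$ has a \emph{chain} in $C_2(\widetilde C)$, the free $\Z\pi$--module on the $2$--cells. The values of the products with chain zero form the subgroup
\[
R^0=[R,RN].
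\]
Indeed, $R/R^0$ is a $\Z\pi$--module, and every commutator in $R^0$ is such a product.

For each $2$--cell $a$ of $C'$, the map $h$ expresses $h_*(r_a')$ as a product of conjugates of the $r_k^{\pm1}$, with chain $h_\#(a)$. Let $w_a$ be the same product with $r_k$ replaced by $r_ku_k$. Define $\phi(x_i)=x_i$, and $\phi(g)=v_g\,h_*(g)$ on the generators $g$ of $\Gamma'$, with unknowns $v_g\in N$. The \emph{errors}
\[
\epsilon_a=\phi(r_a'u_a')\,w_a^{-1}
\]
lie in $N$. We show by induction on $j$ that $u$ and $v$ can be chosen with all $\epsilon_a\in N_jR^0$.

Assume this for $j$. Let $\cM$ be the image of $N_j$ in $P_n/N_{j+1}R^0$. It is centralized by $RN$, so it is a $\Z\pi$--module, and the errors form a cochain $\epsilon\in C^2(C';\cM)$.

This cochain is a cocycle on $C''$. To see this, lift the attaching sphere $\sigma$ of a $3$--cell to $K'$. The lift gives a product of conjugates of the $(r_a'u_a')^{\pm1}$ which has chain $\sigma$ and equals $1$ in $P_n'$. Apply $\phi$, and substitute $\phi(r_a'u_a')=\epsilon_aw_a$. Modulo $N_{j+1}R^0$ we find that $\epsilon(\sigma)^{-1}$ equals a product of conjugates of the $w_a^{\pm1}$ with chain $h_\#\sigma=0$. This product lies in $R^0$, so $\epsilon(\sigma)=0$.

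By hypothesis, $\epsilon=h^*u^\circ-\delta v^\circ$ for some $u^\circ\in C^2(C;\cM)$ and $v^\circ\in C^1(C';\cM)$. Multiply the $u_k$ and $v_g$ by elements of $N_j$ representing these cochains. The subgroup $N_{j+1}R^0$ does not change. The element $\phi(u_a')$ changes only by $[N_j,N]=N_{j+1}$, because $u_a'$ is a product of conjugates of the $x_i^{\pm1}$. In $\cM$, the element $\phi(r_a')$ changes by $\delta v^\circ(a)$, and $w_a$ changes by $h^*u^\circ(a)$. So the new errors lie in $N_{j+1}R^0$.

For $j=n+1$ we conclude that $\phi(r_a'u_a')$ is a product of conjugates of the $(r_ku_k)^{\pm1}$ with chain $h_\#(a)$. This product defines $\Phi$ on the $2$--cell $a$. The maps $p\Phi$ and $hp'$ are homotopic on $BP_n'$, since $C^1$ is aspherical. Their difference on a $2$--cell lies in $\pi_2C\subset C_2(\widetilde C)$, and it vanishes by construction.
\end{proof}

\subsection{Cancelling $1$--handles}
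\begin{lem}\label{lem:cancel}
Let $T$ be obtained from $\partial X\times[0,1]$ by attaching $1$--handles to the top, away from $L$. Let $M'$ be the surgery on $L$ in the new top boundary $\partial_+T$, and let $f_1\colon M'\to K$ be standard. Suppose that $c|_{\partial X}$ extends to a map $T\to C$ which equals $\bar f_1$ on $\partial_+T$ and represents $A$ on $L\times[0,1]$. Then $A$ has a formal slicing $(u,f,H)$ with $f_*[M]=f_{1*}[M']$.
\end{lem}

\begin{proof}
The map $\pi_1\partial X\to\pi$ is onto, and the kernel of $\pi_1K\to\pi$ is nilpotent and normally generated by the $x_i$. As in (G), it follows that the loops in $\partial_+T\smallsetminus\nu L$ which avoid the $1$--handles map onto $\pi_1K$. So for each $1$--handle we can choose a loop which runs over it once, avoids the others, and is null-homotopic in $K$.

Attach $2$--handles along these loops, with any framings, and extend $f_1$ over them. The $2$--handles cancel the $1$--handles. We obtain a product cobordism, which carries $H$, and a map $f$ on its surgered top boundary.
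\end{proof}

\section{Proofs of the theorems}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:values}}\label{subsec:proof-main}
A formal slicing with the stated invariants gives a tower, by Lemma~\ref{lem:lifting} and Proposition~\ref{prop:1-handlebody}. The converse is the case $h=\mathrm{id}$ of the next proposition.

\begin{prop}\label{prop:necessity}
Let $h\colon X^\dagger\to X$ be as in Theorem~\ref{thm:invariance}, with $X$ a $2$--handlebody. Suppose that $A$ supports a twisted tower $\cW\subset X^\dagger$ of order $n\geq1$. Then $hA$ has a formal slicing of order $n$, with $\SL=0$ if $n$ is even and $\cW$ is framed. If $h=\mathrm{id}$, $n\geq2$ and the order $1$ Whitney disks of $\cW$ are framed, then also $\Arf=0$.
\end{prop}

\begin{proof}
\textbf{A spine adapted to the tower.}
A regular neighborhood of the union of $A$ and the balls of (W1) is made of $0$-- and $1$--handles. Build $X^\dagger$ from it by attaching handles of index $1$, $2$ and $3$ away from $\nu L$. Let $X_1'\subset X'\subset X^\dagger$ be the unions of the handles of index at most $1$ and at most $2$, and let $c'\colon X'\to C'$ be the collapse.

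The tower lies in $X_1'$, so Lemma~\ref{lem:longitudes} gives a trivialization $\rho$ of $L\subset\partial X_1'$ of order $n$. The images of the based attaching circles of $X'$ have the form $r_a'u_a'$. Realize $\rho$ by a map to $BP_n'$, and extend it over the $2$--handles by projecting them to the $2$--cells of $K'=K_n'(u')$. This is a formal slicing $(u',f',H')$ of $A$ in $X'$, with $\mu_n(f')=\eta(\tau_n^\infty(\cW))$.

\textbf{Transfer.}
We have $X^\dagger\simeq C''=C'\cup(\text{$3$--cells})$. The attaching spheres of the $3$--handles lie in $\partial X'\smallsetminus\nu L$, so $f'$ lifts them to $K'$. The map $C''\to C$ induced by $h$ is an isomorphism on cohomology with coefficients in any $\Z\pi$--module. Proposition~\ref{prop:transfer} gives $\Phi\colon K'\to K$, and we put $f_1=\Phi f'$.

Turned upside down, the $3$--handles form a cobordism from $\partial X$ to $\partial X'$ made of $1$--handles. Map it to $C$ by $ch$, and add a collar which carries the image of $H'$ and the homotopy $hp'\simeq p\Phi$. Lemma~\ref{lem:cancel} now gives a formal slicing $(u,f,H)$ of $hA$. The homomorphism $\phi$ acts on $N'/N_2'$ by relabeling, so $\mu_n(f)$ is the relabeling of $\eta(\tau_n^\infty(\cW))$. If $n$ is even and $\cW$ is framed, this shows that $\SL=0$.

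\textbf{The Arf invariant.}
Let $h=\mathrm{id}$. Then $X'$, with its collar and the map $f_1$, is a cycle in the sense of \ref{subsec:invariants}. The cycle of $(u,f,H)$ differs from it in two ways. First, the $3$--handle cobordism and its mirror image have been inserted; their union is bordant to a product, compatibly with the map and the bundle isomorphism. Second, the $2$--handles of Lemma~\ref{lem:cancel} have been attached, and on them the map lifts to $K$. Choose their framings so that the bundle isomorphism extends. The two cycles are then bordant, so it suffices to compute $\Arf$ on $X'$.

After a homotopy, the preimage of $z$ in $X'$ consists of parallel copies of the cocores of $X'$, indexed by the points of $\Phi^{-1}(z)$. Removing them from the $2$--handles leaves a spin cobordism from $\partial X_1'$ to $Y'$, over which the map to $BP_n$ extends. So $\Arf_i$ is the Arf invariant of a Seifert surface for $L_i$ in $\partial X_1'$, for some spin structure on $X_1'$. It vanishes by Lemma~\ref{lem:longitudes}(2).
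\end{proof}

For Corollary~\ref{cor:values}, Lemma~\ref{lem:band} and (W2) show that $A$ admits a framed tower of order $n$ with $\tau_n=t$ if and only if $A_t$ admits a framed tower of order $n+1$. Now apply Theorem~\ref{thm:main}.\qed

\subsection{Proof of Theorem~\ref{thm:invariance}}\label{subsec:proof-invariance}
First note that \emph{a formal slicing of order $n$ gives a twisted tower of order $n$ up to trefoils, and a framed one if $n$ is even and $\SL=0$}. Indeed, after Lemma~\ref{lem:lifting}, tying a trefoil into $L_i$ changes the Arf invariant of its Seifert surface. It preserves the existence of $\rho$ and the value $\mu_n(\rho)$, because the exterior of the trefoil has a degree one map to that of the unknot. So Proposition~\ref{prop:1-handlebody} applies.

If $X$ is a $2$--handlebody, the theorem now follows from Proposition~\ref{prop:necessity}. In general we reduce to this case by a standard modification of $h$.

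For spheres, first homotope $h$ to be a diffeomorphism over a ball, and remove that ball and its preimage. Now choose proper arcs in $X$ whose exterior $X^\circ$ is a $2$--handlebody. The preimage of each arc is an arc together with some circles. Since $h$ is onto on $\pi_1$, each circle can be joined to the arc by a band along a path with null-homotopic image, and this is realized by a homotopy of $h$. So we may assume that $h$ is a diffeomorphism over a neighborhood of the arcs. By excision and the five lemma, its restriction over $X^\circ$ is again a $\Z\pi$--homology equivalence. The tower misses the preimage of the arcs by general position.\qed

\subsection{Proof of Theorem~\ref{thm:poincare}}\label{subsec:proof-poincare}
We have $H_4(B,M)\cong H_4(B^+,M^+)\cong H_4(X,\partial X)$. Represent the fundamental class by a map $V\to B$, where $V$ is a connected oriented $4$--manifold with boundary $M$. Then $V^+=V\cup_MM^+$ contains disjoint framed disks bounded by $L$, with exterior $V$. The map $h\colon V^+\to B^+\to X$ has degree one and carries these disks to $A$.

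\textbf{Reduction to a $2$--handlebody.}
As in \ref{subsec:proof-invariance}, make $h$ a diffeomorphism over a neighborhood of arcs whose exterior $X^\circ$ is a $2$--handlebody. We may assume that their preimages miss the disks. Let $V^\circ$ be the exterior of these preimages in $V$. It maps to the homotopy pullback $B^\circ$ of $B\to X\leftarrow X^\circ$. Attaching $2$--cells to the meridians gives a map $(B^\circ)^+\to X^\circ$.

The homotopy fiber of $B\to X$ is connected, and $X^\circ\to X$ is $2$--connected. By the Serre spectral sequence, $H^k(X,B;\cM)\to H^k(X^\circ,B^\circ;\cM)$ is an isomorphism for $k\leq3$ and every $\Z\pi$--module $\cM$. So $H^3(X^\circ,B^\circ;\cM)=0$, and $H^2(X^\circ,B^\circ;\cM)\cong\cM^m$ by evaluation on the meridional $2$--cells. It follows that $H^3(X^\circ,(B^\circ)^+;\cM)=0$.

Changing notation, we may therefore assume that $X$ is a $2$--handlebody and that $H^2(X;\cM)\to H^2(B^+;\cM)$ is onto for all $\cM$. This is all we will use about $B^+\to X$.

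\textbf{Constructing formal slicings.}
Give $B$ a cell structure with one vertex in which the meridians $x_i$ are $1$--cells. Let $\Gamma'$ be the free group on the other $1$--cells. The $2$--cells are attached along words $r_a'u_a'$ with $r_a'\in\Gamma'$ and $u_a'\in N'$. So for each $n$ the $2$--skeleton $B^2$ is contained in $K'=K_n'(u')$. The $3$--skeleton of $B/\bigvee x_i\simeq B^+$ is a complex $C''$ as in Proposition~\ref{prop:transfer}. We obtain $\Phi\colon K'\to K_n(u)$.

Write $V$ as the union of a $2$--handlebody $V'$ and $3$--handles attached away from the surgery solid tori. Homotope $V\to B$ so that it carries $V'$ into $B^2$ and projects the solid tori onto the $x_i$. Apply Lemma~\ref{lem:cancel} to the $3$--handles, turned upside down, and to the composite
\[
f_1\colon\partial V'\to B^2\to K'\to K_n(u).
\]
This gives a formal slicing of order $n$.

By \ref{subsec:proof-invariance}, $A$ admits framed towers of all odd orders up to trefoils. There are only finitely many choices for the set of components that receive a trefoil, so one choice works for all orders.\qed

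\subsection{An example in a closed simply connected manifold}\label{subsec:fano}
In $\CP^2\#7\overline{\CP}{}^2$, let $e_0$ be the class of a line, and index the exceptional classes $e_v$ by the points $v$ of the Fano plane. The seven classes $A_\ell=e_0-\sum_{v\in\ell}e_v$, one for each line $\ell$ of the Fano plane, are pairwise orthogonal and have square $-2$. Ruberman and Starkston \cite{RS} used branched covers to show that this line arrangement has no realization by embedded spheres.

\begin{prop}\label{prop:fano}
The spheres $A_\ell$ admit no twisted Whitney tower of order $2$.
\end{prop}

\begin{proof}
Here $\Gamma=1$ and $M=\#^7\mathbb{RP}^3$. Suppose that $f\colon M\to K_2(u)$ is part of a formal slicing. By Lemma~\ref{lem:lifting}, the exponent sum of $x_\ell$ in $u_k$ is, up to a global sign, the intersection number of $A_\ell$ with the $k$th basis class.

For each point $v$, the four lines which miss $v$ have classes with sum zero mod $2$. So there is a class $a_v\in H^1(K;\Z_2)$ which is nonzero on $x_\ell$ exactly when $v\notin\ell$. Exactly one line misses three given non-collinear points $v,v',v''$. Hence $a_va_{v'}a_{v''}$ evaluates nontrivially on $f_*[M]$.

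On the other hand, $H^3(K;\Z_2)$ injects into $H^3(P_2;\Z_2)$. And all products of one-dimensional classes vanish in the cohomology of the free nilpotent group $P_2$ of class two. This is a contradiction, so Theorem~\ref{thm:main} applies.
\end{proof}

\end{document}
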